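\documentclass[12pt]{amsart}

\usepackage[margin=1.15in]{geometry}
\usepackage{amssymb,amsmath,mathtools}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{rmk}[theorem]{Remark}
\newtheorem{ex}[theorem]{Example}

\newcommand\zz{{\mathbb{Z}}}
\newcommand\rr{{\mathbb{R}}}
\newcommand\cc{{\mathbb{C}}}
\newcommand\pp{{\mathbb{P}}}
\newcommand\sE{{\mathcal{E}}}
\newcommand\sH{{\mathcal{H}}}
\newcommand\sL{{\mathcal{L}}}
\newcommand\sO{{\mathcal{O}}}
\newcommand\tX{{\widetilde{X}}}
\newcommand\eps{\varepsilon}
\newcommand\FS{{\mathrm{FS}}}
\newcommand\mass{{\mathbf{M}}}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{Im}

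\title[Novikov--Shubin invariants of K\"ahler manifolds]{Positivity of the Novikov--Shubin invariants for aspherical compact K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}


\begin{abstract}
Let $X$ be a compact K\"ahler manifold of dimension $n$, and let $\tX$ be a Galois cover with deck group $\Gamma$. The Novikov--Shubin invariants of $\tX$ measure how thin the spectrum of the Hodge Laplacian is near zero. Lott and L\"uck conjectured that they are positive. We prove this whenever a K\"ahler class of $X$ comes from the cohomology of $\Gamma$, and in particular for the universal cover of every aspherical compact K\"ahler manifold. In degree $k\neq n$ the spectral density function is at most $C\lambda^{a|n-k|}$ near zero, where $a>0$ depends only on $n$. Nothing is assumed about the structure of $\Gamma$, or about the growth of a primitive of the K\"ahler form. It follows that these covers are of determinant class.
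\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}
We start from a theorem of Gromov. Let $(X,\omega)$ be a connected compact K\"ahler manifold of complex dimension $n\geq 1$. Let $\tX\to X$ be a connected Galois cover with deck group $\Gamma$, and let $\Delta_k$ be the Hodge Laplacian on square integrable $k$-forms on $\tX$.

\begin{theorem}[Gromov \cite{gr}]\label{gromov}
Suppose that the lift of $\omega$ to $\tX$ has a bounded primitive. Then
\begin{enumerate}
\item[(1)] the kernel of $\Delta_k$ is zero for $k\neq n$;
\item[(2)] there is $\lambda_0>0$ such that no $\Delta_k$ has spectrum in $(0,\lambda_0)$.
\end{enumerate}
\end{theorem}

If $X$ is aspherical, then $\omega$ has a primitive on the universal cover, but one has no control of its size. Part (1) is predicted in this generality by the Singer conjecture. Cao--Xavier \cite{cx} and Jost--Zuo \cite{jz} proved it for primitives of linear growth. It also holds for varieties with semismall Albanese map and residually finite fundamental group \cite{dl}, and for closed aspherical $4$-manifolds \cite{o2}. The resulting inequality $(-1)^n\chi(X)\geq 0$ was proved by Deng--Wang \cite{dw} for aspherical projective manifolds with linear fundamental group.

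These results concern harmonic forms. Part (2), which concerns the rest of the spectrum, is false already for complex tori. In this paper we find a substitute for it that holds for primitives of arbitrary growth.

\subsection{Spectral density functions}
For $\lambda\geq 0$, let $\{a_j\}$ be an orthonormal basis of the spectral subspace of $\Delta_k$ for the interval $[0,\lambda]$. The function $\sum_j|a_j|^2$ is smooth and descends to $X$. The von Neumann dimension
$$F_k(\lambda):=\int_X\sum_j|a_j|^2$$
of this subspace is the \emph{spectral density function}, and $F_k(0)$ is the $k$-th $L^2$-Betti number. The \emph{Novikov--Shubin invariants} \cite{ns} are
$$\alpha_k(\tX):=\liminf_{\lambda\to 0^+}\frac{\log\big(F_k(\lambda)-F_k(0)\big)}{\log\lambda}\in[0,\infty],$$
with the value $\infty$ when there is a spectral gap. They are homotopy invariants \cite{gs}. Other normalizations are in use \cite[Chapter 2]{lu}, but positivity in all degrees means the same thing for each of them.

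\begin{ex}\label{example}
Let $X$ be the product of an elliptic curve and $n-1$ curves of genus two, and let $\tX$ be its universal cover. Then $F_{n-1}(\lambda)$ is comparable to $\lambda$ near zero. So there is no gap, and $\alpha_{n-1}(\tX)=1$.
\end{ex}

Lott and L\"uck \cite[Section 7]{ll} conjectured that the Novikov--Shubin invariants are always positive (and rational, when finite). Positivity is known for abelian deck groups \cite{lo}, for free deck groups \cite{sa}, and for the universal covers of $3$-manifolds \cite{ll} and of compact locally symmetric spaces \cite{ol}. For arbitrary Galois covers of finite complexes it is false, by Grabowski \cite{gra} and Kotowski--Vir\'ag \cite{kv}. These counterexamples leave the question for classifying spaces, which is raised again in \cite[Remark 4.10]{llmsu}.

\subsection{Aspherical K\"ahler manifolds}
We say that $[\omega]$ \emph{comes from $\Gamma$} if it lies in the image of the map $H^2(B\Gamma,\rr)\to H^2(X,\rr)$ induced by the classifying map of $\tX$. For the universal cover, this says precisely that the lift of $\omega$ is exact. The main result of the paper is the following.

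\begin{theorem}\label{main1}
For every $n\geq 1$ there is a number $a=a(n)\in(0,1]$ with the following property. Let $(X,\omega)$ be a connected compact K\"ahler manifold of dimension $n$, and let $\tX$ be a connected Galois cover with deck group $\Gamma$ such that $[\omega]$ comes from $\Gamma$. Then, for $0\leq\lambda\leq 1$,
$$F_k(\lambda)\leq C\lambda^{a|n-k|}\quad (k\neq n),\qquad F_n(\lambda)-F_n(0)\leq C\lambda^{a},$$
where $C$ depends only on $(X,\omega)$.
\end{theorem}

\begin{cor}\label{lottluck}
The universal cover of an aspherical compact K\"ahler manifold of dimension $n$ satisfies $\alpha_k(\tX)\geq a(n)\max\{1,|n-k|\}$ for all $k$. In particular, the positivity conjecture of Lott and L\"uck holds for it.
\end{cor}

Theorem \ref{main1} also applies to all complex submanifolds of aspherical compact K\"ahler manifolds, and more generally to the symplectically aspherical K\"ahler manifolds studied in \cite{ddj}.

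\begin{rmk}
At $\lambda=0$ the estimate gives part (1) of Theorem \ref{gromov}, that is, the conclusion of the Singer conjecture. We do not assume this vanishing in the proof. Our exponent $a(n)$ is effective but small, and Example \ref{example} shows that no exponent larger than $1$ is possible. We do not address rationality, or covers for which no K\"ahler class comes from $\Gamma$.
\end{rmk}

\subsection{Metrics concentrated along the diagonal}
Consider the covering space
$$W:=(\tX\times\tX)/\Gamma$$
of $X\times X$, where $\Gamma$ acts diagonally. The diagonal gives a compact submanifold $D\cong X$ of $W$. Let $\omega_1,\omega_2$ be the two pull-backs of $\omega$ to $W$, and put $\omega_0=\omega_1+\omega_2$. Theorem \ref{main1} rests on a second result, which produces K\"ahler metrics on $W$ in which $D$ has a wide tubular neighbourhood.

\begin{theorem}\label{main2}
Assume that $[\omega]$ comes from $\Gamma$. There are constants $M_0,C,c>0$ depending only on $(X,\omega)$, and $\kappa$ depending only on $n$, such that the following holds. For $M\geq M_0$, put $A=M\omega_1+\omega_2$. Then there are a smooth function $\varphi$ and a smooth closed $2n$-form $\tau$ on $W$, both with compact support, such that
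\begin{enumerate}
\item[(1)] $A':=A+dd^c\varphi\geq c\,\omega_0$ and $|\varphi|\leq CM^\kappa$;
\item[(2)] the $L^2$-norm of $\tau$ with respect to $A'$ is at most $C$;
\item[(3)] $\left|\int_W u\wedge\tau-\int_D u\right|\leq C\sup_W|du|_{\omega_0}$ for every smooth $2n$-form $u$.
\end{enumerate}
\end{theorem}

The link between the two theorems is as follows. The Schwartz kernel of the spectral projection of $\Delta_k$ for $[0,\lambda]$ gives a $2n$-form on $W$. Its integral over $D$ is $\pm F_k(\lambda)$, and its squared norm for $A$ is $M^{k-n}F_k(\lambda)$. By the Hodge--Riemann relations, the harmonic norm of a cohomology class is the same for $A$ and $A'$. We show that this remains approximately true for almost harmonic forms, as long as $\lambda$ is smaller than a negative power of $M+\sup|\varphi|$. Pairing with $\tau$ then gives $F_k(\lambda)\leq CM^{k-n}$. So the polynomial decay of $F_k$ comes from the polynomial bound on $\varphi$.

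That bound is the main difficulty. The form $\omega_1-\omega_2$ is exact, but we have no estimate for a primitive. We use only that its products with closed forms vanish on compact cycles. If the potential were too negative, then one of its sublevel sets would have a very small boundary. After a map to projective spaces, we close this set up to a cycle by Almgren's isoperimetric inequality, and the result contradicts a comparison of Monge--Amp\`ere masses.

Several ingredients are borrowed. Concentration of mass along a diagonal is an idea of Demailly--P\u{a}un \cite{dp}. That large covers carry a lot of local positivity is familiar from Koll\'ar \cite{kol} and Di Cerbo--Di Cerbo \cite{dd}. Smoothing by Bergman kernels is due to Demailly \cite{d2}, and the use of the comparison principle to bound a potential from below follows Ko{\l}odziej \cite{ko}.

\subsection{Application}
The cover $\tX$ is of \emph{determinant class} if $\int_{(0,1]}\log\lambda\,dF_k(\lambda)>-\infty$ for all $k$. This is the condition under which the $L^2$-torsion is a well defined real number \cite[Chapter 3]{lu}. It holds when $\Gamma$ satisfies the determinant conjecture, for instance when $\Gamma$ is sofic \cite{es}, but that conjecture fails for general groups \cite{o1}.

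\begin{cor}\label{application}
Under the assumptions of Theorem \ref{main1}, the following hold.
\begin{enumerate}
\item[(a)] The cover $\tX$ is of determinant class.
\item[(b)] For $t\geq 1$ we have $\tr_\Gamma e^{-t\Delta_k}-F_k(0)\leq Ct^{-a\max\{1,|n-k|\}}$.
\item[(c)] Let $\Gamma'\subset\Gamma$ have finite index, and suppose that each nontrivial element of $\Gamma'$ moves each point of $\tX$ by more than $R\geq 1$. Then, for $k\neq n$,
$$b_k(\tX/\Gamma')\leq C\,[\Gamma:\Gamma']\,R^{-2a|n-k|}.$$
\end{enumerate}
\end{cor}

The fact that positive Novikov--Shubin invariants lead to bounds like (c) was found by Clair--Whyte \cite{cw}.

\medskip

\noindent{\it Convention:}
From now on $[\omega]$ comes from $\Gamma$, and $N=2n$ is the complex dimension of $W$. The letters $C,c$ denote positive constants that depend only on $(X,\omega)$. The symbol $\poly(m)$ denotes a quantity $Cm^\kappa$, where $\kappa$ depends only on $n$. All of these may change from line to line. We put $d^cu=\im\partial u$ for real $u$, so that $dd^c=i\partial\bar\partial$. A Hermitian line bundle with local weight $e^{-g}$ has curvature $dd^cg$. A function $u$ is $\gamma$-psh if $u+g$ is plurisubharmonic for each local potential $g$ of $\gamma$.

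\section{Preliminaries}

\subsection{The blow-up of the diagonal}\label{blowup}

\begin{lemma}\label{exact}
The form $\theta:=\omega_1-\omega_2$ is exact on $W$.
\end{lemma}
\begin{proof}
Both projections $\tX\times\tX\to\tX$ are $\Gamma$-equivariant. Hence both compositions $W\to X\to B\Gamma$ classify the principal bundle $\tX\times\tX\to W$, and they are homotopic.
\end{proof}

Cover $D$ by finitely many charts with coordinates $(x,v)$, where $x,y$ are copies of a coordinate system of $X$ on the two factors and $v=y-x$. Patching the functions $|v|^2$ by a partition of unity, we get a smooth function $\sigma:W\to[0,1]$ which vanishes only on $D$ and equals $1$ outside a small neighbourhood of $D$. In each chart, near $D$, it has the form $\sum h_{ij}v_i\bar v_j$ with $(h_{ij})$ smooth and positive definite. Put $\nu=dd^c|v|^2$. Near $D$, the form $\omega_0$ is comparable to $\omega_1+\nu$, and
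\begin{equation}\label{hessian}
c\nu-C\sigma\omega_0\leq dd^c\sigma\leq C\nu+C\sigma\omega_0.
\end{equation}

Let $V$ be the blow-up of $W$ along $D$, with exceptional divisor $E$. Forms and functions on $W$ keep their names when pulled back to $V$. Then $\sigma=|s_E|^2$ for a smooth metric on $\sO(E)$, where $s_E$ is the canonical section. The curvature $e$ of this metric has compact support, it is negative on the fibres of $E\to D$, and $e=-dd^c\log\sigma$ away from $E$. The theorems are insensitive to multiplying $\omega$ by a constant. So we may assume that $\frac12\omega_0-e$ is positive on $V$. Then
$$\beta:=\omega_0-e\geq\tfrac12\omega_0$$
is a complete K\"ahler form on $V$. Norms and integrals of functions on $V$ refer to $\beta$, unless we say otherwise.

A small neighbourhood of $D$ is a copy of a neighbourhood of the diagonal of $X\times X$. Therefore $(V,\beta)$ has bounded geometry, with constants independent of the cover. For each $p\in V$ we choose a holomorphic chart $z_p$, centred at $p$, onto the ball of radius $4$ in $\cc^N$, and we write $B_p(r)=\{|z_p|<r\}$. We do this so that $\beta$ is uniformly comparable to the Euclidean metric, and so that the transition maps and suitable potentials of $\omega_1,\omega_2,e$ have uniformly bounded derivatives of each order. We also fix points $p_i$ such that the balls $B_i:=B_{p_i}(1)$ cover $V$, and the family $\{B_{p_i}(4)\}$ has bounded multiplicity. We make the same choices for $(W,\omega_0)$.

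\subsection{Bergman densities}
Call a form $\gamma=t_1\omega_1+t_2\omega_2+je$ \emph{admissible} if $t_1,t_2\in\rr$ and $j\in\zz$. Put $\|\gamma\|=1+|t_1|+|t_2|+|j|$. Let $\widehat V$ be the universal cover of $V$. It maps to $\tX\times\tX$, so $\omega_1$ and $\omega_2$ are exact on it. An exact real $(1,1)$-form is the curvature of a unitary connection on the trivial line bundle. Hence the lift of an admissible $\gamma$ is the curvature of a Hermitian holomorphic line bundle $\sL_\gamma$ on $\widehat V$. This bundle is unique up to isometric isomorphism, since $\widehat V$ is simply connected. In particular, every deck transformation lifts to a holomorphic isometry of $\sL_\gamma$.

Let $\sH_\gamma$ be the Hilbert space of $L^2$ holomorphic sections of $\sL_\gamma$. Suppose that a closed subspace is invariant under all these lifts, and let $\{s_j\}$ be an orthonormal basis of it. Then $\sum|s_j|^2$ descends to a smooth function on $V$, the \emph{density} of the subspace. Let $\rho_\gamma$ be the density of $\sH_\gamma$ itself. Thus $\rho_\gamma(p)=\sup|s(p)|^2/\|s\|^2$, where we identify each $B_p(4)$ with one of its lifts. In a local frame,
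\begin{equation}\label{local}
\rho_\gamma=|f|^2e^{-g},\qquad dd^cg=\gamma,\qquad \|g\|_{C^2}\leq C\|\gamma\|,
\end{equation}
where $f$ is a holomorphic map with values in $\ell^2$.

\begin{lemma}\label{bergman}
There is an integer $q\geq 1$, depending only on $(X,\omega)$, such that the following hold for all admissible $\gamma$ and all $p\in V$.
\begin{enumerate}
\item[(1)] Every holomorphic section $s$ satisfies $\sup_{B_p(1)}|s|^2\leq C\|\gamma\|^N\int_{B_p(2)}|s|^2$. In particular, $\rho_\gamma\leq C\|\gamma\|^N$.
\item[(2)] If $u\leq 0$ is a bounded $(\gamma-q\beta)$-psh function on $V$, then
$$\rho_\gamma(p)\geq ce^{u(p)}\qquad\text{and}\qquad\rho_\gamma(p)\geq e^{-C\|\gamma\|}\Big(\int_{B_p(1)}e^{-u}\Big)^{-1}.$$
\end{enumerate}
\end{lemma}
\begin{proof}
On a ball of radius $\|\gamma\|^{-1/2}$, the form $\gamma$ has a potential bounded by $C$. So (1) is the mean value inequality.

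For (2), fix a cut-off function $0\leq\chi\leq1$ supported in $B_p(1)$ and equal to $1$ on $B_p(1/2)$. On $\widehat V$ consider the weight $u'=u+N\chi\log|z_p|^2\leq 0$, where the second term lives on a single lift of $B_p(1)$. If $q$ is large, then $\gamma+dd^cu'+\mathrm{Ric}(\beta)\geq\beta$. Let $s$ be a holomorphic section over $B_p(1)$. The $L^2$ existence theorem on complete K\"ahler manifolds \cite[Th\'eor\`eme 5.1]{d1} gives a section $s'$ with $\bar\partial s'=\bar\partial(\chi s)$ and
$$\int|s'|^2e^{-u'}\leq C\int|\bar\partial(\chi s)|^2e^{-u'}\leq C\int_{B_p(1)}|s|^2e^{-u}.$$
The pole of the weight forces $s'(p)=0$. Testing $\rho_\gamma$ on $\chi s-s'$, we obtain
$$|s(p)|^2\leq C\rho_\gamma(p)\int_{B_p(1)}|s|^2e^{-u}.$$
By the Ohsawa--Takegoshi theorem \cite{ot}, there is an $s$ with $s(p)\neq0$ for which the last integral is at most $C|s(p)|^2e^{-u(p)}$. This gives the first inequality. For the second, take for $s$ the frame used in (\ref{local}).
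\end{proof}

\subsection{Plurisubharmonic functions}
We use the following facts from Bedford--Taylor theory \cite{bt,gz}. Here $\gamma$ is a smooth closed real $(1,1)$-form on $V$, and $u,u'$ are locally bounded $\gamma$-psh functions.
\begin{enumerate}
\item[(P1)] (Chern--Levine--Nirenberg inequality.) If $\gamma=Q\beta$ with $Q\geq 1$, and $|u|\leq Q$, then $\int_{B_i}(\gamma+dd^cu)^N\leq CQ^N$. The same holds on $(W,\omega_0)$.
\item[(P2)] (Comparison principle.) If $O=\{u<u'\}$ is relatively compact, then $\int_O(\gamma+dd^cu')^N\leq\int_O(\gamma+dd^cu)^N$.
\item[(P3)] If a bounded $\gamma$-psh function exists, then there is a largest $\gamma$-psh function $\phi\leq 0$. It satisfies $(\gamma+dd^c\phi)^N=0$ on the open set $\{\phi<0\}$.
\end{enumerate}

\begin{lemma}\label{mass}
Let $Q\geq 1$, and let $\Omega$ be a union of at most $Q$ of the balls $B_i$. Let $u\leq Q$ be a locally bounded $Q\beta$-psh function such that $u\geq -Q$ outside a compact subset of $\Omega$. Then $\int_\Omega(Q\beta+dd^cu)^N\leq CQ^{N+1}$.
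\end{lemma}
\begin{proof}
By Stokes' theorem, the integral does not change when $u$ is replaced by $\max\{u,-Q\}$. Now apply (P1) to each ball.
\end{proof}

\begin{lemma}\label{skoda}
Let $K\geq 1$, and let $u\leq K$ be plurisubharmonic on $\{|z|<3\}\subset\cc^N$. Suppose that
$$\max_{|z-z_0|\leq r}u\geq\tfrac25\log r-K\qquad\text{for all }|z_0|\leq 1\text{ and }0<r\leq 1.$$
Then $\int_{|z|<1}e^{-u}\leq Ce^{5K}$.
\end{lemma}
\begin{proof}
Fix $z_0$, and denote the above maximum by $f(r)$. It is a convex function of $\log r$. For $r=e^{-10K}$ we have $f(r)\geq -5K$, hence
$$f(4r)-f(r)\leq\frac{f(1)-f(r)}{10K}\log 4\leq\tfrac35\log 4<1.$$
Choose $z_1$ with $|z_1-z_0|\leq r$ and $u(z_1)=f(r)$. Then $u-u(z_1)<1$ on the ball of radius $3r$ about $z_1$. By \cite[Theorem 4.4.5]{ho}, a plurisubharmonic function $u'<1$ on the unit ball with $u'(0)=0$ satisfies $\int_{|z|<1/2}e^{-u'}\leq C$. After rescaling, this gives $\int_{|z-z_0|<r/2}e^{-u}\leq Cr^{2N}e^{5K}$. The unit ball is covered by $Cr^{-2N}$ such balls.
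\end{proof}

We also need the following form of the Demailly--P\u{a}un theorem. It comes with no estimates.

\begin{theorem}[{Collins--Tosatti \cite[Theorem 1.1]{ct}}]\label{collins}
Let $Z$ be a compact analytic subset of a K\"ahler manifold $(V,\beta)$, and let $\alpha$ be a smooth closed real $(1,1)$-form on $V$. Suppose that $\int_Y\alpha^j\wedge\beta^{\dim Y-j}>0$ for all irreducible analytic subsets $Y\subset Z$ and all $1\leq j\leq\dim Y$. Then there is a smooth function $u$ on a neighbourhood of $Z$ with $\alpha+dd^cu>0$.
\end{theorem}

\section{Exact forms and small boundaries}

In this section we bound the integral of certain exact forms over a domain by the volume of its boundary, without using the size of a primitive. Let $\omega_\FS=dd^c\log|z|^2$ be the Fubini--Study form on $\pp(\ell^2)$, and let $g_\FS$ be its metric. The metric of a positive $(1,1)$-form $\varpi$ is denoted by $g_\varpi$.

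\begin{defn}
Let $\varpi\geq\beta$ be a K\"ahler form on $V$, and let $Q\geq 1$. A closed $2$-form $\xi$ on $V$ is \emph{$(\varpi,Q)$-projective} if
$$\xi=t\,\Phi^*\omega_\FS+\zeta,\qquad |t|\leq 1,\qquad \Phi^*g_\FS\leq Qg_\varpi,\qquad|\zeta|_\beta\leq Q,$$
where $t$ is a real number and $\Phi:V\to\pp(\ell^2)$ is induced by a smooth map to the unit sphere of $\ell^2$.
\end{defn}

Note that $\zeta$ is closed, and that $\xi$ itself may be arbitrarily large with respect to $\beta$.

\begin{prop}\label{filling}
Let $\xi_1,\dots,\xi_{N-1}$ be $(\varpi,Q)$-projective, and let $S\subset V$ be a compact domain with smooth boundary. If $\vol_\varpi(\partial S)\leq cQ^{-N}$, then
$$\Big|\int_S\theta\wedge\xi_1\wedge\dots\wedge\xi_{N-1}\Big|\leq CQ^{2N}\vol_\varpi(\partial S).$$
\end{prop}
\begin{proof}
Write $\xi_j=t_j\Phi_j^*\omega_\FS+\zeta_j$. By truncating coordinates, each $\Phi_j|_S$ is a $C^1$-limit of maps to finite dimensional projective spaces. So, after doubling $Q$, it suffices to treat maps $\Phi_j:S\to\pp^r$, provided that the constants do not depend on $r$. Put
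$$Y=V\times(\pp^r)^{N-1},\qquad G=(\mathrm{id},\Phi_1,\dots,\Phi_{N-1}):S\to Y.$$
Our integrand is $G^*\Theta$, where $\Theta=\theta\wedge\bigwedge_j(t_j\omega_{\FS,j}+\zeta_j)$. By Lemma \ref{exact}, $\Theta=d\Xi$ for some smooth form $\Xi$ on $Y$. The comass of $\Theta$ is at most $CQ^{N-1}$.

We claim that there are a smooth map $\iota$ from $Y$ to a Hilbert space, and a smooth map $\pi$ from the $\delta$-neighbourhood of $\iota(Y)$ to $Y$, such that $\pi\circ\iota=\mathrm{id}$ and both maps have derivative bounded by $C$. Here $\delta>0$ and $C$ are independent of $r$, and $\iota$ sends each compact set into a finite dimensional subspace. It is enough to check this for each factor.

For $\pp^r$, send a line to its orthogonal projector, in the space of Hermitian matrices with the Hilbert--Schmidt norm. On the $\frac14$-neighbourhood of the image, use
$$H\mapsto\frac1{2\pi i}\oint_{|z-1|=1/2}(z-H)^{-1}dz,$$
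whose derivative has norm at most $8$. For $V$, take $\iota=(\chi_i,\chi_iz_{p_i})_i$, where $\chi_i$ is a standard cut-off function equal to $1$ on $B_i$ and supported in $B_{p_i}(2)$. Let $(y_i,y_i')_i$ be within $\delta$ of $\iota(p)$. The number of indices with $y_i>1/2$ is bounded, and at least one has $y_i>3/4$. For these indices the points $z_{p_i}^{-1}(y'_i/y_i)$ are within $C\delta$ of $p$. Let $\pi$ be their Riemannian centre of mass with weights $\vartheta(y_i)$, where $\vartheta\geq 0$ is smooth, vanishes on $(-\infty,1/2]$ and equals $1$ on $[3/4,\infty)$. This proves the claim.

Now $T=(\iota\circ G)_*[\partial S]$ is an integral $(2N-1)$-cycle in a Euclidean space, of mass
$$\mass(T)\leq CQ^N\vol_\varpi(\partial S).$$
Let $R$ be a mass minimizing integral current with $\partial R=T$. Almgren's isoperimetric inequality \cite{al} states that $\mass(R)\leq C\,\mass(T)^{2N/(2N-1)}$, with a constant that depends only on $N$ and not on the ambient dimension. By the monotonicity formula \cite[\S17]{si}, a point of the support of $R$ at distance $d$ from the support of $T$ forces $\mass(R)\geq cd^{2N}$. So, if the constant in the hypothesis is small enough, then $\mass(R)\leq\mass(T)$ and $R$ is supported in the domain of $\pi$. Therefore
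$$\Big|\int_SG^*\Theta\Big|=|T(\pi^*\Xi)|=|R(\pi^*\Theta)|\leq CQ^{N-1}\mass(T),$$
as required.
\end{proof}

The next lemma supplies projective forms from local holomorphic data. We need it because $V$ need not carry a positive line bundle.

\begin{lemma}\label{patch}
Let $\{U_i\}$ be a countable locally finite open cover of $V$. Let $\chi_i$ be smooth real functions supported in $U_i$, with $\sum\chi_i^2=1$ and $\sum|d\chi_i|^2\leq C$. Let $\Lambda\geq1$, and let $u$ be a smooth function such that on each $U_i$
$$u=\log|f_i|^2-g_i,\qquad |dg_i|+|dd^cg_i|\leq\Lambda,$$
with $f_i:U_i\to\ell^2\setminus\{0\}$ holomorphic. Then there is a smooth map to the unit sphere of $\ell^2$ whose projectivization $\Phi$ satisfies
$$|dd^cu-\Phi^*\omega_\FS|\leq C\Lambda,\qquad \Phi^*g_\FS\leq C\,g_{C\Lambda^2\beta+dd^cu}.$$
\end{lemma}
\begin{proof}
For a smooth map $y$ to the unit sphere, put $\eta_y=\im\langle dy,y\rangle$. The pull-back of $\omega_\FS$ is $d\eta_y$, and the pull-back of $g_\FS$ is a fixed multiple of $|dy-\sqrt{-1}\,\eta_y\,y|^2$. For $y_i=f_i/|f_i|$ we have $\eta_{y_i}=d^cu+d^cg_i$. Take $y=(\chi_iy_i)_i$, with values in $\bigoplus_i\ell^2\cong\ell^2$. Then
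$$\eta_y=d^cu+\sum_i\chi_i^2\,d^cg_i,$$
which gives the first estimate. The $i$-th component of $dy-\sqrt{-1}\,\eta_y\,y$ is
$$d\chi_i\,y_i+\sqrt{-1}\,\chi_i(\eta_{y_i}-\eta_y)\,y_i+\chi_i\big(dy_i-\sqrt{-1}\,\eta_{y_i}y_i\big).$$
Here $|\eta_{y_i}-\eta_y|\leq C\Lambda$. The squared norm of the last bracket is a fixed multiple of the quadratic form associated with $dd^c\log|f_i|^2\leq dd^cu+C\Lambda\beta$. Summing over $i$ gives the second estimate.
\end{proof}

\section{Monge--Amp\`ere masses and polynomial potentials}

Throughout this section $m\geq m_0$ is an integer, where $m_0\geq q$ is a sufficiently large constant. We study the admissible form
\begin{equation}\label{alpha}
\alpha:=\beta+m(2\omega_1-e)=(m+1)\beta+m\theta.
\end{equation}
The first expression shows that $\alpha$ is positive away from a compact set. The second shows that it is cohomologous to a K\"ahler form. Our goal is the following.

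\begin{prop}\label{potential}
There is a smooth function $\Psi$ on $V$ with
$$|\Psi|\leq\poly(m)\qquad\text{and}\qquad\alpha+(q+1)\beta+dd^c\Psi\geq 0.$$
\end{prop}

We begin with a potential that is controlled outside a set of polynomial size. Inside this set it is bounded, but we have no estimate for it.

\begin{prop}\label{envelope}
There are a union $\Omega$ of at most $\poly(m)$ of the balls $B_i$, a number $1\leq h_0\leq Cm$, and a bounded $\alpha$-psh function $\phi\leq 0$, such that
\begin{enumerate}
\item[(1)] $\phi\geq -h_0$ outside a compact subset of $\Omega$;
\item[(2)] $(\alpha+dd^c\phi)^N=0$ on $\{\phi<0\}$.
\end{enumerate}
\end{prop}
\begin{proof}
Put $\gamma=q(\beta+2m\omega_1)$. Lemma \ref{bergman} with $u=0$ gives $\rho_\gamma\geq c_0$ for a constant $c_0>0$. Let $\widehat E\subset\widehat V$ be the preimage of $E$, and let $\sH^j\subset\sH_\gamma$ consist of the sections vanishing to order at least $j$ along $\widehat E$. Write $\rho_\gamma=\rho'+\rho''$, where $\rho'$ is the density of $\sH^{qm}$ and $\rho''$ is that of its orthogonal complement. We claim that
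\begin{equation}\label{codim}
\int_V\rho''\leq Cm^N.
\end{equation}

Fix $0\leq j<qm$. The map $s\mapsto(s/s_E^j)|_{\widehat E}$ sends $\sH^j\ominus\sH^{j+1}$ injectively to the space of $L^2$ holomorphic sections of $\sL_\gamma\otimes\sO(-j\widehat E)$ over $\widehat E$. It is bounded by the Cauchy estimates, and it commutes with the lifts of the deck transformations. So does the isometry $U$ in its polar decomposition. Let $\{s_i\}$ be an orthonormal basis of $\sH^j\ominus\sH^{j+1}$. The function
$$\Big|\sum_i(Us_i)(y)\otimes\overline{s_i(x)}\Big|^2$$
on $\widehat E\times\widehat V$ is invariant under the diagonal action of $\pi_1(V)$. Integrating it over the quotient in the two possible orders gives
$$\int_V\sum_i|s_i|^2=\int_E\sum_i|Us_i|^2.$$
The right integrand is at most $Cm^{N-1}$, by the proof of Lemma \ref{bergman}(1) applied on $\widehat E$. Since $E$ is compact, summing over $j$ proves (\ref{codim}).

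By (\ref{codim}) and Lemma \ref{bergman}(1), we have $\sum_i\sup_{B_i}\rho''\leq Cm^{2N}$. So at most $Cm^{2N}$ of the balls $B_i$ meet the closed set $\Sigma=\{\rho''\geq c_0/2\}$. Let $\Omega$ be their union. Then $\Sigma$ is a compact subset of $\Omega$.

After division by $s_E^{qm}$, the elements of $\sH^{qm}$ are holomorphic sections of a line bundle with curvature $q\alpha$. Hence
$$\phi_0=\tfrac1q\log\rho'-m\log\sigma$$
extends to an $\alpha$-psh function on $V$, which is continuous outside the analytic set $Z=\{\phi_0=-\infty\}$. We have $\phi_0\geq -C$ outside $\Sigma$, so $Z$ is compact. The integrals of $\log\sigma$ over the balls $B_p(1)$ are uniformly bounded, so the mean value inequality gives $\phi_0\leq Cm$ everywhere.

Let $Y\subset Z$ be irreducible of dimension $d\geq j\geq 1$. By (\ref{alpha}) and Lemma \ref{exact},
$$\int_Y\alpha^j\wedge\beta^{d-j}=(m+1)^j\int_Y\beta^d>0.$$
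Theorem \ref{collins} therefore gives a smooth $\alpha$-psh function $u$ near $Z$. On a smaller, relatively compact neighbourhood of $Z$, replace $\phi_0$ by $\max\{\phi_0,u-t\}$. For $t$ large, this produces a bounded $\alpha$-psh function on $V$ lying between $\phi_0$ and $Cm$. Let $\phi$ be the function given by (P3). Then $\phi$ is bounded and satisfies (2), and $\phi\geq\phi_0-Cm$ gives (1).
\end{proof}

Next we replace $\phi$ by a function to which Lemma \ref{patch} applies. For an integer $l\geq m$, put
$$\psi:=\tfrac1l\log\rho_{l\alpha+q\beta},\qquad\alpha':=\alpha+\tfrac ql\beta,\qquad\omega_\psi:=\alpha'+dd^c\psi.$$
We have $\|l\alpha+q\beta\|\leq Cl^2$. As $m_0$ is large, Lemma \ref{bergman} with $u=l\phi$ gives
\begin{equation}\label{sandwich}
\phi-1\leq\psi\leq 1.
\end{equation}
By (\ref{local}), the function $\psi$ is smooth and $\omega_\psi\geq 0$.

\begin{prop}\label{smallmass}
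Put $h_1=l(2h_0+2)+2$. Then $\{\psi\leq -h_1\}$ is a compact subset of $\Omega$, and
$$\int_{\{\psi\leq -h_1\}}\omega_\psi^N\leq\frac{\poly(m)}{l},$$
where the numerator does not depend on $l$.
\end{prop}
\begin{proof}
Consider the set
$$O=\big\{(1+\tfrac1l)\phi<\psi-2h_0-1\big\}.$$
On $O$ we have $\phi<-h_0$, because $\psi\leq 1$. So $O$ is relatively compact in $\Omega$. If $\psi\leq -h_1$ at a point, then (\ref{sandwich}) gives
$$(1+\tfrac1l)\phi\leq\psi+1+\tfrac1l(\psi+1)<\psi-2h_0-1$$
there. Thus $\{\psi\leq -h_1\}\subset O$.

Choose $\alpha''=\alpha+\frac{Cm}l\beta$ such that $\alpha''\geq\alpha'$ and $\zeta:=\alpha''-(1+\frac1l)\alpha$ satisfies $0\leq\zeta\leq\frac{2Cm}l\beta$. Both $\psi$ and $(1+\frac1l)\phi$ are $\alpha''$-psh. By (P2),
$$\int_O\omega_\psi^N\leq\int_O(\alpha''+dd^c\psi)^N\leq\int_O\Big((1+\tfrac1l)(\alpha+dd^c\phi)+\zeta\Big)^N.$$
Expand the last power. The term without $\zeta$ vanishes by Proposition \ref{envelope}(2). Each of the other terms is at most $\frac{Cm}l\int_\Omega(\alpha+\beta+dd^c\phi)^N$. This integral is at most $\poly(m)$ by Lemma \ref{mass} and Proposition \ref{envelope}(1).
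\end{proof}

Define the constant
$$c_1=5^{-N}\int_{|z|\leq 1}\big(dd^c\log(1+|z|^2)\big)^N>0.$$
We now fix $l$, with $m\leq l\leq\poly(m)$, so that the bound in Proposition \ref{smallmass} is at most $c_1/2$. Then $h_1\leq\poly(m)$. The following is the key step.

\begin{prop}\label{lelong}
For every $p\in V$ and every $0<\eps\leq 1/2$,
$$\max_{|z_p|\leq\eps}\psi\geq\tfrac25\log\eps-\poly(m),$$
where the last term does not depend on $p$ or $\eps$.
\end{prop}
\begin{proof}
Write $z=z_p$. Fix a cut-off function $0\leq\chi\leq 1$, equal to $1$ for $|z|\leq 1/2$ and supported in $|z|\leq 3/4$. Put
$$w=\tfrac15\chi\log(|z|^2+\eps^2)\leq 0,\qquad\omega_w=\big(m+1+\tfrac ql\big)\beta+dd^cw.$$
We have $dd^cw\geq -C\beta$ uniformly in $\eps$, so $\omega_w\geq\beta$. By scaling, $\int_{|z|\leq\eps}\omega_w^N\geq c_1$. Put $u=w-\psi$. By (\ref{alpha}),
\begin{equation}\label{difference}
\omega_w-\omega_\psi=dd^cu-m\theta.
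\end{equation}
Suppose that $h\geq h_1$ and that $u>2h$ on $\{|z|\leq\eps\}$. We will show that $h\leq\poly(m)$. Since $w\geq\frac25\log\eps$, this proves the proposition.

\smallskip
\emph{Step 1: a lower bound.} Let $t\in[h,2h]$ be a regular value of $u$, and put $S_t=\{u\geq t\}$. Then
$$\{|z|\leq\eps\}\subset S_t\subset\{\psi\leq -h_1\}.$$
In particular, $S_t$ is a compact domain in $\Omega$ with smooth boundary. Let $T$ be the closed positive form $\sum_{j=0}^{N-1}\omega_w^j\wedge\omega_\psi^{N-1-j}$. The gradient of $u$ points into $S_t$, so $\int_{S_t}dd^cu\wedge T=\int_{\partial S_t}d^cu\wedge T\leq 0$. Using (\ref{difference}), we get
\begin{equation}\label{lower}
\frac{c_1}2\leq\int_{S_t}(\omega_w^N-\omega_\psi^N)=\int_{S_t}(dd^cu-m\theta)\wedge T\leq m\Big|\int_{S_t}\theta\wedge T\Big|.
\end{equation}

\smallskip
\emph{Step 2: a small boundary.} Consider the K\"ahler form $\varpi=\omega_\psi+\omega_w\geq\beta$. Enlarge $\Omega$ by a bounded number of balls $B_i$ that cover the support of $w$. Lemma \ref{mass}, applied to $\psi+w$, then shows that $\int_\Omega\varpi^N\leq\poly(m)$, uniformly in $\eps$. By (\ref{difference}) we have $-dd^cu\leq Cm\,\varpi$. In this step, gradients and volumes refer to $\varpi$. Stokes' theorem gives
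$$\int_{\partial S_t}|\nabla u|=-C\int_{S_t}dd^cu\wedge\varpi^{N-1}\leq\poly(m),$$
and the coarea formula gives
$$\int_h^{2h}\Big(\int_{\partial S_t}|\nabla u|^{-1}\Big)dt\leq\vol_\varpi(\Omega)\leq\poly(m).$$
By Sard's theorem and the Cauchy--Schwarz inequality, there is a regular value $t\in[h,2h]$ with
\begin{equation}\label{neck}
\vol_\varpi(\partial S_t)\leq\poly(m)\,h^{-1/2}.
\end{equation}

\smallskip
\emph{Step 3: an upper bound.} By (\ref{local}), Lemma \ref{patch} applies to $l\psi$, with the cover $\{B_{p_i}(2)\}$ and $\Lambda=Cl^2$. It also applies to $5w$, with $\Lambda=C$ and a cover by two sets. On $B_p(1)$ take $f=(\eps,z)$ and $g=(1-\chi)\log(|z|^2+\eps^2)$. On the complement of $\{|z|\leq 1/4\}$ take $f=1$ and $g=-5w$. Hence $\omega_\psi$ and $\omega_w$ are $(\varpi,Q)$-projective with $Q\leq\poly(m)$, uniformly in $\eps$.

Take $t$ as in (\ref{neck}). If $S_t$ fails the hypothesis of Proposition \ref{filling}, then $h\leq\poly(m)$ by (\ref{neck}). Otherwise we apply that proposition to each summand of $T$, and (\ref{lower}) becomes $c_1/2\leq\poly(m)h^{-1/2}$. Again $h\leq\poly(m)$.
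\end{proof}

\begin{proof}[Proof of Proposition \ref{potential}]
Fix $p\in V$, and let $g$ be a potential of $\alpha'$ on $B_p(4)$ with $|g|\leq Cm$. For $|z_0|\leq 1$ and $r\leq 1$, the set $\{|z_p-z_0|\leq r\}$ contains a ball $\{|z_{p'}|\leq cr\}$. So, by Proposition \ref{lelong}, the function $\psi+g$ satisfies the hypotheses of Lemma \ref{skoda} with $K=\poly(m)$. It follows that $\int_{B_p(1)}e^{-\psi}\leq e^{\poly(m)}$.

Put $\gamma=\alpha+(q+1)\beta$ and $\Psi=\log\rho_\gamma$. Since $l\geq q$, the function $\psi-1\leq 0$ is $(\gamma-q\beta)$-psh. Lemma \ref{bergman} gives $-\poly(m)\leq\Psi\leq\log(Cm^N)$. By (\ref{local}), the function $\Psi$ is smooth and $\gamma$-psh.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Put $q'=q+3$ and $m=\lfloor q'(M-1)/2\rfloor$. Then
$$\alpha+(q+2)\beta=(2m+q')\omega_1+q'\omega_2-(m+q')e\leq q'A-(m+q')e.$$
On $W\setminus D=V\setminus E$, define $\varphi_1=\big(\Psi+(m+q')\log\sigma\big)/q'$. The coefficient of $\log\sigma$ lies between $M/2$ and $M$, and $|\Psi|\leq K_1$ with $K_1=\poly(M)$. Proposition \ref{potential} gives
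$$A+dd^c\varphi_1\geq\beta/q'\geq c\,\omega_0.$$

We remove the pole of $\varphi_1$ by means of a local model. For $0<\eps\leq 1$ one has, away from $D$,
$$dd^c\log(\sigma+\eps^2)=\frac{\sigma^2}{(\sigma+\eps^2)^2}\,dd^c\log\sigma+\frac{\eps^2}{(\sigma+\eps^2)^2}\,dd^c\sigma.$$
Since $dd^c\log\sigma\geq-\omega_0$, (\ref{hessian}) bounds this from below by $c\eps^2(\sigma+\eps^2)^{-2}\nu-C\omega_0$ near $D$. On $U=\{\sigma\leq1/\Lambda\}$ we also have $\Lambda\,dd^c\sigma\geq c\Lambda\nu-C\omega_0$. Recall that $\omega_0\leq C(\omega_1+\nu)$. So we can fix constants $\Lambda$ and $C_1\geq 2$, independent of $\eps$ and $M$, such that $g_\eps=\log(\sigma+\eps^2)+\Lambda\sigma$ satisfies
$$dd^cg_\eps\geq\frac{c\,\eps^2}{(\sigma+\eps^2)^2}\,\nu-C_1\omega_1\qquad\text{on }U.$$
Put $\varphi_2=\frac M{2C_1}g_\eps-K_2$, with $K_2$ to be chosen. Then $A+dd^c\varphi_2\geq\frac12\omega_0$ on $U$. On $\{\sigma\leq\eps^2\}$ we have
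\begin{equation}\label{tube}
cM(\omega_1+\eps^{-2}\nu)\leq A+dd^c\varphi_2\leq CM(\omega_1+\eps^{-2}\nu),
\end{equation}
where the upper bound follows from (\ref{hessian}) and $dd^c\log(\sigma+\eps^2)\leq dd^c\sigma/(\sigma+\eps^2)$.

Since $g_\eps\leq 2$ on $U$, we can choose $K_2=\poly(M)$, independent of $\eps$ and at least $\log\Lambda$, so that $\varphi_2\leq\varphi_1-2$ on $\partial U$. Now fix $\eps=e^{-K_1-K_2-2}$. On $\{0<\sigma\leq\eps^2\}$,
$$\varphi_2-\varphi_1\geq\big(\tfrac M4\log\eps^2-K_2\big)-\big(\tfrac M2\log\eps^2+K_1\big)\geq 2.$$
We use a regularized maximum that agrees with the maximum when its arguments differ by at least $1$. It preserves smoothness and common lower bounds for $dd^c$ \cite[I.5.18]{d3}. Let $\varphi_3$ be the regularized maximum of $\varphi_1$ and $\varphi_2$ on $U$, and let $\varphi_3=\varphi_1$ elsewhere. It is smooth on $W$ and equals $\varphi_2$ on $\{\sigma\leq\eps^2\}$. Moreover, $A+dd^c\varphi_3\geq c\,\omega_0$ and $|\varphi_3|\leq K_3$ with $K_3=\poly(M)$.

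By bounded geometry, $W$ has a smooth exhaustion function with bounded first and second derivatives. Composing it with a slowly varying cut-off function, we get a smooth compactly supported function $b$ with $-2K_3-3\leq b\leq 0$, with $b=-2K_3-3$ on $U$, and with $dd^cb\geq-\frac12\omega_0$. Let $\varphi$ be the regularized maximum of $\varphi_3-K_3-1$ and $b$. It has compact support and satisfies (1), and $A'=A+dd^c\varphi_2$ on $\{\sigma\leq\eps^2\}$.

Finally, fix a Thom form $\tau_0$ supported in the open unit disc bundle of $TX$. For a small constant $c_2$, the map
$$J(x,\xi)=\big(x,\exp_x(c_2\eps\xi)\big)$$
identifies this disc bundle with a neighbourhood of $D$ inside $\{\sigma\leq\eps^2\}$. Put $\tau=J_*\tau_0$. In the coordinates $(x,v/\eps)$, the map $J$ differs from $(x,c_2\xi)$ by $O(\eps)$ in $C^1$. So (\ref{tube}) shows that $J^*g_{A'}$ is uniformly comparable to $M$ times a fixed metric. The $L^2$-norm of a form of middle degree does not change when the metric is scaled, and (2) follows. For (3), let $H$ be the homotopy operator of the radial contraction of the disc bundle. The difference between $J^*u$ and the pull-back of $u|_D$ is $dH(J^*u)+H(J^*du)$. Hence
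$$\int_Wu\wedge\tau-\int_Du=\int H(J^*du)\wedge\tau_0.$$
This gives (3), since the derivative of $J$ is bounded with respect to $\omega_0$.
\end{proof}

\section{Small eigenvalues and the Hodge--Riemann relations}

Let $M,A,A',\varphi,\tau$ be as in Theorem \ref{main2}. Both $A$ and $A'$ are complete K\"ahler metrics on $W$. We write $\|\cdot\|$, $L$, $\Delta_A$ for the $L^2$-norm, the Lefschetz operator and the Laplacian of $A$, and $\|\cdot\|'$, $L'$, $\Delta_{A'}$ for those of $A'$. On a complete K\"ahler manifold, the Laplacian is essentially self-adjoint on compactly supported forms. Its spectral projections commute with $d$, with the Hodge star, with the Lefschetz operator and its adjoint, and with the decomposition into types \cite{gr,d3}. The norms of $L$ and $L'$ depend only on $N$.

For $0<s\leq 1$, let $\sE_s$ be the spectral subspace of $\Delta_A$ for $[0,s^2]$. It consists of smooth forms, it is preserved by $d$ and $L$, and $\|du\|\leq s\|u\|$ for $u\in\sE_s$.

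\begin{lemma}\label{distortion}
There is a number $1\leq Q\leq\poly(M)$ such that, for all $u\in\sE_1$,
$$\sup_W|u|_{\omega_0}+\|u\|'+\|d^c\varphi\wedge u\|'\leq Q\|u\|.$$
\end{lemma}
\begin{proof}
The metrics $A\geq\omega_0$ have bounded geometry, uniformly in $M$. Let $B_i$ now denote the balls chosen on $W$. Interior elliptic estimates and the Sobolev inequality give
$$\sum_i\sup_{B_i}|u|_A^2\leq C\sum_{j=0}^{N}\|\Delta_A^ju\|^2\leq C\|u\|^2.$$
Since $A'\geq c\,\omega_0\geq cA/M$, we have $|u|_{A'}\leq C|u|_{\omega_0}\leq\poly(M)|u|_A$. So it suffices to bound
$$\int_{B_i}(A')^N\qquad\text{and}\qquad\int_{B_i}d\varphi\wedge d^c\varphi\wedge(A')^{N-1}$$
by $\poly(M)$. Put $K=1+\sup|\varphi|$. Then
$$4KA+dd^c(\varphi+K)^2\geq 2A'+2\,d\varphi\wedge d^c\varphi,$$
so both bounds follow from (P1) applied to $(\varphi+K)^2$.
\end{proof}

\begin{prop}\label{period}
Let $s\leq Q^{-4}$. Then every $2n$-form $u\in\sE_s$ satisfies $\left|\int_Du\right|\leq C\|u\|$.
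\end{prop}
\begin{proof}
Put $\mu=\sqrt s$, so that $\mu Q^2\leq 1$. Let $\Pi$ be the spectral projection of $\Delta_{A'}$ for $[0,\mu^2]$. We first show that $\Pi$ nearly preserves the intersection pairing and the Lefschetz operator.

Let $u_1,u_2$ be smooth forms of complementary degrees which, together with their differentials, are square integrable. Let $G$ be the inverse of $\Delta_{A'}$ on the range of $1-\Pi$, extended by zero. Then $(1-\Pi)u_1=dd^*Gu_1+d^*G\,du_1$, where $d^*$ refers to $A'$. The operator $d^*G$ has norm at most $1/\mu$. Integrating by parts, we find
\begin{equation}\label{pairing}
\Big|\int_Wu_1\wedge u_2-\int_W\Pi u_1\wedge\Pi u_2\Big|\leq\frac{\|u_1\|'\,\|du_2\|'+\|du_1\|'\,\|u_2\|'}{\mu}.
\end{equation}
For $u_1,u_2\in\sE_s$, the right side is at most $2\mu Q^2\|u_1\|\|u_2\|$ by Lemma \ref{distortion}.

For any $u\in\sE_s$ we have
$$L'\Pi u-\Pi Lu=\Pi(dd^c\varphi\wedge u)=\Pi d(d^c\varphi\wedge u)+\Pi(d^c\varphi\wedge du).$$
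By Lemma \ref{distortion}, this has norm at most $(\mu+s)Q\|u\|$. Iterating, we get for $j\leq N+1$
\begin{equation}\label{lefschetz}
\|(L')^j\Pi u-\Pi L^ju\|'\leq C\mu Q\|u\|.
\end{equation}

We claim that
\begin{equation}\label{norm}
\|\Pi u\|'\leq C\|u\|\qquad\text{for all }u\in\sE_s.
\end{equation}
By the Lefschetz decomposition and (\ref{lefschetz}), we may assume that $u$ is primitive for $A$, of pure type and of degree $N-j$. Put $u'=\Pi u$. It has the same type. Write $u'=u_0'+u_1'$, with $u'_0$ primitive for $A'$ and $u'_1$ in the image of $L'$. This decomposition is orthogonal, both for the metric and for the form $\int u'\wedge(L')^j\overline{u'}$. By the pointwise Hodge--Riemann relations, the value of this form on $u_0'$ has modulus $j!\,(\|u'_0\|')^2$. By the pointwise hard Lefschetz theorem, $\|u'_1\|'\leq C\|(L')^{j+1}u'\|'$. Therefore
$$(\|u'\|')^2\leq C\Big|\int_Wu'\wedge(L')^j\overline{u'}\Big|+C\big(\|(L')^{j+1}u'\|'\big)^2.$$
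Since $L^{j+1}u=0$, the second term is at most $C\mu^2Q^2\|u\|^2$ by (\ref{lefschetz}). For the first term we use $\|u'\|'\leq Q\|u\|$, (\ref{lefschetz}) and (\ref{pairing}). They show that the integral differs from $\int_Wu\wedge L^j\bar u$ by at most $C\mu Q^2\|u\|^2$. As $\mu Q^2\leq1$, this proves (\ref{norm}).

Now let $u\in\sE_s$ have degree $2n$. Apply (\ref{pairing}) to $u$ and the closed form $\tau$. Together with (\ref{norm}) and Theorem \ref{main2}(2), it gives
$$\Big|\int_Wu\wedge\tau\Big|\leq\big(\|\Pi u\|'+\mu Q\|u\|\big)\|\tau\|'\leq C\|u\|.$$
Since $\sup|du|_{\omega_0}\leq sQ\|u\|\leq\|u\|$, Theorem \ref{main2}(3) completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
Let $k<n$ and $\lambda>0$. Let $P$ be the spectral projection of $\Delta_k$ for $[0,\lambda]$, and let $\{a_j\}$ be an orthonormal basis of its range consisting of real forms. The series
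$$u_\lambda(x,y)=\sum_j(*a_j)(x)\wedge a_j(y)$$
converges locally in $C^\infty$ on $\tX\times\tX$, by elliptic regularity. It does not depend on the basis, so it descends to a $2n$-form on $W$. By definition,
$$\Big|\int_Du_\lambda\Big|=F_k(\lambda).$$

To compute the norm of $u_\lambda$, integrate first over $y\in\tX$, and then over $x$ in a fundamental domain. This shows that its squared norm for $\omega_0$ is $F_k(\lambda)$. Multiplying the metric of the first factor by $M$ multiplies the squared norm of a $(2n-k)$-form on it by $M^{k-n}$. Hence
$$\|u_\lambda\|^2=M^{k-n}F_k(\lambda).$$

We have $\Delta_A=M^{-1}\Delta_x+\Delta_y$, where $\Delta_x,\Delta_y$ are the Laplacians of the two factors. The squared norm of $\Delta_x^i\Delta_y^ju_\lambda$ for $\omega_0$ is $\tr_\Gamma(\Delta_k^{2i+2j}P)$, which is at most $\lambda^{2i+2j}F_k(\lambda)$. All these forms have degree $2n-k$ in the first variable. So $\|\Delta_A^ju_\lambda\|\leq(2\lambda)^j\|u_\lambda\|$ for all $j$. By the spectral theorem, $u_\lambda\in\sE_s$ whenever $2\lambda\leq s^2$.

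Thus Proposition \ref{period} applies to $u_\lambda$ when $2\lambda\leq Q^{-8}$. It gives $F_k(\lambda)^2\leq CM^{k-n}F_k(\lambda)$. In other words, there are a constant $C_2$ and an exponent $\kappa\geq 1$, the latter depending only on $n$, such that
$$F_k(\lambda)\leq CM^{k-n}\qquad\text{whenever }M\geq M_0\text{ and }C_2M^\kappa\lambda\leq 1.$$
Put $a=1/\kappa$. For small $\lambda$ we take $M=(C_2\lambda)^{-a}$ and obtain $F_k(\lambda)\leq C\lambda^{a(n-k)}$. The case $\lambda=0$ follows by monotonicity. The remaining $\lambda\leq 1$ are covered by the local elliptic estimate $F_k(1)\leq C$.

The Hodge star gives $F_k=F_{2n-k}$, which settles the case $k>n$. Finally, $d\oplus d^*$ maps the spectral subspace of $\Delta_n$ for $(0,\lambda]$ injectively and equivariantly into the corresponding subspaces in degrees $n+1$ and $n-1$. Hence
$$F_n(\lambda)-F_n(0)\leq F_{n-1}(\lambda)+F_{n+1}(\lambda)\leq C\lambda^a.$$
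This proves Theorem \ref{main1}, and Corollary \ref{lottluck} is the special case $X=B\Gamma$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{application}]
Part (a) follows from $F_k(\lambda)-F_k(0)\leq C\lambda^a$ by integration by parts.

Put $b=a\max\{1,|n-k|\}$, so that $b\leq n$. The short time bound for the heat kernel gives $F_k(\lambda)\leq C\lambda^n$ for $\lambda\geq 1$. Together with Theorem \ref{main1}, this yields
$$F_k(\lambda/t)-F_k(0)\leq Ct^{-b}(1+\lambda)^n\qquad(\lambda\geq 0,\ t\geq 1).$$
So, for each fixed Schwartz function $f$,
\begin{equation}\label{trace}
\int_{(0,\infty)}\big|f(\sqrt{t\lambda})\big|\,dF_k(\lambda)\leq Ct^{-b}.
\end{equation}
The choice $f(x)=e^{-x^2}$ gives (b).

For (c), take $f\geq 0$ even, with $f(0)=1$ and with Fourier transform supported in $[-1,1]$. By finite propagation speed, the kernel of $f(R\sqrt{\Delta_k})$ vanishes on pairs of points at distance more than $R$. The kernel of the corresponding operator on $\tX/\Gamma'$ is its sum over $\Gamma'$, so the two kernels agree on the diagonal. Therefore
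$$b_k(\tX/\Gamma')\leq[\Gamma:\Gamma']\,\tr_\Gamma f(R\sqrt{\Delta_k}).$$
Since $F_k(0)=0$ for $k\neq n$, the claim follows from (\ref{trace}) with $t=R^2$.
\end{proof}

\end{document}
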